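# Future nonlinear stability of Coleman–De Luccia bubbles for the Einstein–scalar field system with a positive double-well potential, without symmetry assumptions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Einstein–scalar field system in four dimensions near a Coleman–De Luccia bubble, the smooth solution in which an expanding, self-gravitating domain wall separates two de Sitter vacua. Under a condition on one ordinary differential operator, we prove that all small perturbations of the bubble are future causally geodesically complete. Along each causal geodesic the solution either settles into one of the two vacua or converges exponentially to the bubble. For every double-well potential, and almost every value of the cosmological constant in the range where the top of the barrier satisfies $V''<-4H^2$, we show that a bubble satisfying this condition exists. The wall need not be thin and gravity need not be weak. The proof combines a high-order energy estimate, which leaves finitely many non-decaying modes, with a reduction of these modes to ordinary differential equations, which shows that they are infinitesimal changes of coordinates.

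## Introduction

This paper is about the long-time behaviour of domain walls in general relativity. The equations are

$$\operatorname{Ric}(g)=d\phi\otimes d\phi+V(\phi)\,g,\qquad \Box_g\phi=V'(\phi), \tag{1}$$

for a Lorentzian metric $g$ and a real function $\phi$ on a four-manifold. The potential is a positive double well:

**(V)** $V\in C^\infty(\mathbb R)$ is positive, tends to $+\infty$ at $\pm\infty$, and has exactly three critical points $\phi_-<0<\phi_+$, with $V''(\phi_\pm)>0>V''(0)$.

A *bounce* is a solution on an interval $[0,\rho_1]$ of

$$\ddot\Phi+3\frac{\dot a}{a}\dot\Phi=V'(\Phi),\qquad \ddot a=-\frac a3\big(\dot\Phi^2+V(\Phi)\big), \tag{2}$$

such that $a$ and $\dot\Phi$ are positive in the interior and vanish at both ends, $\dot a(0)=1=-\dot a(\rho_1)$, and $\phi_-<\Phi(0)<0<\Phi(\rho_1)<\phi_+$. It defines Cauchy data on $S^3$ (metric, second fundamental form, field and its normal derivative):

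$$\bar h=d\rho^2+a^2g_{S^2},\qquad \bar K=0,\qquad \bar\phi_0=\Phi,\qquad \bar\phi_1=0. \tag{3}$$

Their development is the *bubble* of Coleman and De Luccia [CDL]. It contains a wall region $d\rho^2+a^2\omega$, where $\omega$ is the metric of three-dimensional unit de Sitter space. On either side of this region, behind a horizon, lies an open Friedmann universe.

These solutions are the standard model for the decay of a false vacuum and for open inflation, and their perturbations have been much studied in physics. Thin walls on a fixed spacetime were treated by Adams, Freese and Widrow [AFW] and by Garriga and Vilenkin [GV]. Garriga, Montes, Sasaki and Tanaka [GMST] derived the linear perturbation theory of (1) around a bubble. Tanaka [Ta] showed that the resulting scalar operator has no negative mode for the bounce of least action. Thick walls between vacua of equal energy were investigated in [BCG].

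On the mathematical side, de Sitter space is stable by Friedrich [Fr]. Ringström [Ri1] proved future stability for (1) when $\phi$ is near one positive nondegenerate minimum of $V$, and Rodnianski and Speck [RS] treated fluids. For slowly rotating Kerr–de Sitter black holes, stability is due to Hintz and Vasy [HV], and to Fournodavlos and Schlue [FS] in the expanding region. None of these results covers a region in which the field keeps crossing a potential barrier, and Rendall [Re, §7.6] lists domain walls among the phenomena of accelerated expansion that await rigorous treatment. The closest nonlinear theorem we know of is Wong's [Wo]. It concerns timelike hypersurfaces of constant mean curvature in Minkowski space, that is, infinitely thin walls without gravity.

Our result is the following.

**Theorem 1.** *Let $U$ be a smooth function, and let $\mathcal I$ be the interval of those $\Lambda\in\mathbb R$ for which $V=U+\Lambda$ satisfies* (V) *and*

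$$V''(0)<-\tfrac43V(0). \tag{4}$$

*For almost every $\Lambda\in\mathcal I$ there is a bounce with the following property. All smooth solutions of the constraint equations that are close enough to (3), in a fixed Sobolev norm, have a future causally geodesically complete maximal development. Along each causal geodesic the solution is either asymptotically de Sitter with $\phi\to\phi_-$, or asymptotically de Sitter with $\phi\to\phi_+$, or converges to the bubble up to diffeomorphisms. All three cases occur.*

For $U=\frac14(\phi^2-v^2)^2$ with $v^2<3$, for instance, $\mathcal I=(0,\frac14v^2(3-v^2))$. Condition (4) is the familiar criterion $V''<-4H^2$, $H^2=V/3$, of [JS]. Since the third case occurs, there is an open set of Cauchy data for which some freely falling observers never see the field approach a vacuum.

The proof goes as follows. The bubble is conformally flat, and in suitable coordinates a dilation $D$ is one of its isometries. An observer who stays near the wall runs into the centre of this dilation. The problem thus takes the form of a stability problem for a self-similar solution in a backward light cone, which we treat with a semigroup, as in [Do].

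The first step is an energy estimate. Each derivative gains one power of the scale, while the lower-order terms cost a power that does not depend on the number of derivatives. This is the red-shift at the two horizons. At high regularity it leaves only a finite-dimensional space of linearized solutions that fail to decay.

The second step shows that those among them which satisfy the constraints are pure gauge. Translations along the wall reduce the question to plane-symmetric modes. The geometry of the level sets of $\phi$ then reduces it to two ordinary differential equations. One has no non-decaying solutions besides constants. The other is governed by the linearization of Espinosa's equation for the tunnelling potential [Es]. In Appendix A we construct a bounce for which this operator has the right sign.

That non-decaying gauge modes can be tolerated is an idea of [HV], where they are handled within a Nash–Moser scheme. Here we remove them by a change of coordinates after each step of finite length. Each step halves the distance to the bubble and loses no derivative. If the observer leaves the wall, we stop and apply Ringström's theorem.

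# Chapter 1. Main Theorem and Preliminary Results

## 1.1 Statement of the main theorem

**Notations.** Points of $\mathbb R^{1+3}$ are written $(t,X)$ with $X=(x,y)\in\mathbb R\times\mathbb R^2$. The Minkowski metric is $m$, the open ball $\{|X|<R\}$ is $B_R$, and $D=t\partial_t+X\cdot\partial_X$.

In §1.2 we define *strictly stable* bounces (Definition 1.4). We also write part of the bubble as $(\bar g,\bar\phi)$, with $\bar g=w^{-2}m$, on a domain containing $\{t<0\}$, and we fix a radius $R\ge16$.

For two data sets on the same manifold, $\varepsilon_j$ denotes their distance in $H^j\times H^{j-1}\times H^j\times H^{j-1}$. Let $(M,g,\phi)$ be the maximal globally hyperbolic development of smooth data on $S^3$. A *patch* is a smooth, spacelike, acausal embedding $\iota:\bar B_R\to M$. We write $\varepsilon_j(\iota)$ for the distance between the data induced by $\iota$ and those of the bubble on $\{-1\}\times B_R$. A causal geodesic $c$ *crosses* $\iota$ if it meets $\iota(\bar B_4)$. The terms *de Sitter ball* and *core* are defined after Theorem 1.6.

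**Theorem 1.1 (Main theorem).** *Assume* (V) *and let $(a,\Phi)$ be a strictly stable bounce. There are $k\in\mathbb N$ and $\varepsilon_*,C>0$ such that the following holds for smooth data on $S^3$ that satisfy the constraints and whose distance $\varepsilon=\varepsilon_k$ to (3) is at most $\varepsilon_*$. Every inextendible causal geodesic $c$ of $M$ is future complete and is of exactly one of the following types.*

- *Type $\pm$: $c$ meets the core of a de Sitter ball for $\phi_\pm$. In particular $\phi\to\phi_\pm$ along $c$.*
- *Type $0$: $c$ crosses a sequence of patches $\iota_n$, at affine parameters tending to $+\infty$, with*
$$\varepsilon_k(\iota_n)\le C2^{-n}\varepsilon .$$
*The proper time between consecutive crossings is at most $C$. The values of $\phi$ at the crossings stay in a compact subset of $(\phi_-,\phi_+)$.*

*The points of $S^3$ whose normal geodesic is of type $-$, respectively $+$, form two disjoint nonempty open sets. Those of type $0$ form a nonempty compact set separating them.*

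Theorem 1 follows from Theorem 1.1 and Proposition A.1. Theorem 1.1 is obtained by iterating the next statement. Normalize $c$ by $g(\dot c,\dot c)=-\mu^2$ with $\mu\in\{0,1\}$. If $c$ crosses $\iota$, let $e(\iota)=-g(\dot c,\mathbf n)\ge\mu$, where $\mathbf n$ is the future unit normal at the crossing.

**Theorem 1.2 (Iteration argument).** *Under the same assumptions on $V$ and $(a,\Phi)$, there are $k\in\mathbb N$, constants $\nu,\varepsilon_{**},C>0$ and a compact set $I\subset(\phi_-,\phi_+)$ with the following property. Put*
$$\mathbf E(\iota)=\varepsilon_{k-1}(\iota)+\nu\,\varepsilon_k(\iota).$$
*If an inextendible causal geodesic $c$ crosses a patch $\iota$ with $\mathbf E(\iota)\le\varepsilon_{**}$, then either*

*(i) $c$ meets the core of a de Sitter ball, or*

*(ii) $c$ later crosses a patch $\iota'$ with*
$$\mathbf E(\iota')\le\tfrac12\mathbf E(\iota),\qquad e(\iota')\le\tfrac12e(\iota)+C\mu .$$
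*In this case the affine length between the two crossings is at least $1/(Ce(\iota))$, the proper time is at most $C$, and $\phi\in I$ at the first crossing.*

## 1.2 Preliminary results

### 1.2.1 The bounce and its Jacobi operator

**Lemma 1.3.** *For each $p\in\mathbb R$, system (2) has a unique local solution with $a=0$, $\dot a=1$, $\Phi=p$, $\dot\Phi=0$ at $\rho=0$. The functions $a/\rho$ and $\Phi$ are smooth in $\sigma=\rho^2$, in $p$, and in an additive constant in $V$. They continue smoothly, as solutions, to small $\sigma<0$.*

*Proof.* With $\alpha=a/\rho$ and $\beta=\dot\Phi/\rho$ regarded as functions of $\sigma$, the problem reads

$$\beta=\alpha^{-3}\int_0^1\theta^3\big[\alpha^3V'(\Phi)\big](\theta^2\sigma)\,d\theta,\qquad \Phi=p+\sigma\int_0^1\theta\,\beta(\theta^2\sigma)\,d\theta,$$

$$\alpha=1-\frac\sigma3\int_0^1\theta(1-\theta)\big[\alpha\,(\sigma\beta^2+V(\Phi))\big](\theta^2\sigma)\,d\theta .$$

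Substitute $\sigma=\epsilon\sigma'$ with $\sigma'\in[0,1]$. This gives a fixed point problem for $(\alpha,\Phi)\in C^0([0,1])^2$ which is smooth in $\epsilon$ and in the parameters, and trivial at $\epsilon=0$. Apply the implicit function theorem and evaluate at $\sigma'=1$. ∎

Put $\ell=\dot a/a$ and $N=\dot\Phi$. These solutions satisfy

$$\ell^2=a^{-2}+\tfrac13\big(\tfrac12N^2-V\big),\qquad \dot\ell=-a^{-2}-\tfrac12N^2,\qquad \frac d{d\rho}(a^3N)=a^3V'. \tag{1.1}$$

Suppose $V'(p)\ne0$. As long as $N\neq0$, regard $\frac12N^2$ as a function $z_p(\phi)$ of the field. Since $\Phi=p+\frac18V'(p)\sigma+O(\sigma^2)$, the function $z_p(\phi)$ is smooth in $(\phi,p)$ up to $\phi=p$, and

$$z_p(\phi)=\tfrac14V'(p)(\phi-p)+O\big((\phi-p)^2\big).$$

From $z'=V'-3\ell N$ and $3\dot\ell=-3\ell^2-2z-V$ we obtain

$$z''=\mathcal G(\phi,z,z'):=V''+V+2z+\frac{(V'-z')(V'-4z')}{6z}. \tag{1.2}$$

This is the equation of [Es] for $V-z$.

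Now let $(a,\Phi)$ be a bounce with end values $p<q$, so that $z=z_p=z_q$. Both $z$ and $a^2$ are smooth on $[p,q]$ and have simple zeros at the ends. The linearization of (1.2) is

$$J=\partial_\phi^2-\mathcal G_{z'}\partial_\phi-\mathcal G_z=P^{-1}\partial_\phi P\,\partial_\phi-\mathcal G_z,\qquad P=\frac{a^5}{\sqrt{2z}},$$

because $P'/P=(5V'-8z')/(6z)=-\mathcal G_{z'}$. If $d$ is the distance from $\phi$ to $\{p,q\}$, then $P\simeq d^2$. The functions

$$Y_-=-\partial_pz_p,\qquad Y_+=\partial_qz_q$$

solve $JY=0$. The first is smooth and positive at $p$, and the second is smooth and positive at $q$. Their role in counting negative modes was observed in [Ta].

**Definition 1.4.** The bounce is *strictly stable* if $Y_->0$ on $[p,q)$ and $Y_-,Y_+$ are linearly independent.

In that case $(Y_-/Y_+)'$ is a nonzero multiple of $1/(PY_+^2)$ near $q$. Hence

$$Y_-\simeq d^{-1}\ \text{ near } q,\qquad Y_-'/Y_-=O(d^{-1})\ \text{ on }(p,q). \tag{1.3}$$

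### 1.2.2 Geometry of the bubble

Continue the bounce through either end to $\sigma=-T^2$ and put $b=T\alpha$. This gives an open Friedmann solution $-dT^2+b^2g_{\mathbb H^3}$ of (1), with

$$\Phi_{TT}+3\frac{b_T}b\Phi_T=-V'(\Phi),\qquad \Big(\frac{b_T}{b}\Big)^2=b^{-2}+\tfrac13\big(\tfrac12\Phi_T^2+V\big).$$

The expansion rate $b_T/b$ is bounded below by a positive constant. The energy $\frac12\Phi_T^2+V$ decreases and starts below $V(0)$. So the solution is global, $b$ grows exponentially, and by LaSalle's principle

$$(\Phi,\Phi_T,b_T/b)\to\big(\phi_\pm,0,\sqrt{V(\phi_\pm)/3}\big)\qquad(T\to\infty). \tag{1.4}$$

Introduce conformal coordinates by $d\eta=d\rho/a$ and $d\zeta=dT/b$, and set

$$(t,x)=e^{-\tau}(-\cosh\eta,\sinh\eta),\qquad w=e^{-\tau}/a\qquad\text{for } |x|<-t,$$
$$(t,x)=e^{-\tau}(\sinh\zeta,\pm\cosh\zeta),\qquad w=e^{-\tau}/b\qquad\text{for } \pm x>|t| .$$

Then $\bar g=w^{-2}m$ is the Friedmann metric in the two lateral wedges. In the wall region $|x|<-t$ it is

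$$\bar g=d\rho^2+a^2\omega,\qquad \omega=-d\tau^2+e^{2\tau}dy^2 . \tag{1.5}$$

These pieces join smoothly for a suitable choice of the additive constants in $\zeta$. Indeed, put $\xi=x/|t|$. Near $\xi=-1$ the quantity $(1+\xi)/(1-\xi)$ equals $e^{2\eta}$ on one side and $-e^{2\zeta}$ on the other. Both are a positive constant times $\sigma\exp\int_0^\sigma(\alpha^{-1}-1)\,d\sigma'/\sigma'$. So $\xi$ and $\sigma$ are smoothly equivalent coordinates, and $W=w/|t|$ satisfies $W^{-2}=\sigma\alpha^2/(1-\xi^2)$, which is smooth and positive. The same holds at $\xi=1$. The field is a function $\bar\phi(\xi)$, and it maps $[-1,1]$ diffeomorphically onto $[p,q]$.

The limits $\zeta_\pm$ of $\zeta$ as $T\to\infty$ are finite. The chart therefore covers the set

$$\mathcal S=\{t<\mathfrak t(x)\},\qquad \mathfrak t(x)=|x|\tanh\zeta_{\pm}\ \text{ for }\pm x\ge0 .$$

**Lemma 1.5.** *The additive constant in $\eta$ can be chosen so that $\zeta_\pm\ge0$. Then $\mathcal S\supset\{t<0\}$.*

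*Proof.* Changing the constant shifts $\zeta_+$ and $\zeta_-$ by opposite amounts, so we may assume $\zeta_+=\zeta_-$. By (1), the tensor $2w^{-1}\partial^2w-d\bar\phi\otimes d\bar\phi$ is a multiple of $m$. Its $yy$ components vanish, so it is zero, and $w$ is convex along segments in $\mathcal S$. If $\zeta_\pm<0$, then $w(-1,\cdot)$ is convex and positive on a bounded interval and tends to zero at both ends. This is impossible. ∎

The dilation $D$ and the translations in $y$ preserve $(\bar g,\bar\phi)$. We fix

$$c_*=\max\tanh\zeta_\pm<1,\qquad t_*=\frac{7c_*}{1-c_*},\qquad R=16+3t_* .$$

For the global picture, recall that $(\{t<0\},t^{-2}m)$ is the part $\xi_0+\xi_1>0$ of the de Sitter space $dS_4=\{-\xi_0^2+\xi_1^2+\dots+\xi_4^2=1\}$, through

$$|t|=(\xi_0+\xi_1)^{-1},\qquad (x,y)=|t|\,(\xi_4,\xi_2,\xi_3).$$

Thus $\bar g=W(\xi_4)^{-2}g_{dS_4}$ and $\bar\phi=\bar\phi(\xi_4)$ extend to all of $dS_4$. They are invariant under the Lorentz group acting on $(\xi_0,\dots,\xi_3)$. Prolonging the two future Friedmann regions to all $T>0$ gives a globally hyperbolic solution $\bar M$. Its data on the Cauchy surface $\{\xi_0=0\}$ are (3).

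### 1.2.3 Results quoted from the literature

We use the local theory of (1) in wave gauge, the existence of maximal developments, and Cauchy stability [CG, Ri2]. A compact spacelike acausal ball in $M$ extends to a spacelike Cauchy surface [BS]. Consequently, any globally hyperbolic development of the data on its interior embeds isometrically in $M$, with causally convex image.

We also need the following form of Ringström's local theorem.

**Theorem 1.6** ([Ri1, Theorem 2]). *Let $V(\phi_*)=3H^2$ with $H>0$, $V'(\phi_*)=0$ and $V''(\phi_*)>0$. There are $r,\epsilon>0$ and $k_0\in\mathbb N$ such that the following holds. If smooth Cauchy data for (1) on $B_{4r}$ are $\epsilon$-close in $C^{k_0}$ to $(\delta_{ij},H\delta_{ij},\phi_*,0)$, then in their maximal development all causal geodesics starting in $B_r$ are future complete. They remain in a region in which the metric has de Sitter asymptotics, and $\phi\to\phi_*$ along them.*

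A *de Sitter ball* for $\phi_\pm$ is a spacelike acausal embedding of $\bar B_{4r}$ in $M$ that satisfies this hypothesis with $\phi_*=\phi_\pm$. Its *core* is the image of $B_r$.

Finally we use Hennion's criterion [He]. Let $\mathcal B\subset\mathcal B'$ be a compact embedding of Banach spaces and let $S$ be bounded on both. If $\|S^nf\|_{\mathcal B}\le C\theta^n\|f\|_{\mathcal B}+C_n\|f\|_{\mathcal B'}$ for all $n$, then the essential spectral radius of $S$ on $\mathcal B$ is at most $\theta$.

# Chapter 2. Energy Estimates

In this chapter we show that the evolution contracts the highest derivatives. At the linear level this isolates a finite-dimensional space of non-decaying solutions. Strict stability is not used here.

## 2.1 The reduced system

On $\mathcal S$ write

$$g=w^{-2}(m+\gamma),\qquad \phi=\bar\phi+\psi,\qquad u=(\gamma,\psi),$$

and let $\Upsilon^\lambda=g^{\alpha\beta}(\Gamma-\bar\Gamma)^\lambda_{\alpha\beta}$. Replacing $\operatorname{Ric}_{\alpha\beta}$ by $\operatorname{Ric}_{\alpha\beta}-\nabla_{(\alpha}\Upsilon_{\beta)}$ in (1) gives

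$$\big((m+\gamma)^{-1}\big)^{\alpha\beta}\partial_\alpha\partial_\beta u=\mathcal F(t,x,u,\partial u),\qquad \mathcal F(t,x,0,0)=0, \tag{2.1}$$

with $\mathcal F$ smooth. The system is invariant under $u\mapsto u(s\,\cdot)$, $s>0$, and under translations in $y$. Its linearization is

$$\Box_mv=A^\alpha\partial_\alpha v+Bv, \tag{2.2}$$

where $A^\alpha$ and $B$ are smooth functions of $(t,x)$, homogeneous of degrees $-1$ and $-2$.

If the constraints and $\Upsilon=0$ hold initially, then $\Upsilon\equiv0$ and (2.1) implies (1). The same is true for (2.2) and the linearization $\Upsilon'$ of $\Upsilon$.

For a vector field $Z$ we write

$$\mathcal L_Z=\big(w^2\mathcal L_Z\bar g,\ Z\bar\phi\big)$$

and call such a perturbation *pure gauge*. It solves the linearization of (1), and

$$\Upsilon'(\mathcal L_Z)=\Box_{\bar g}Z+\operatorname{Ric}(\bar g)Z,\qquad D\mathcal L_Z=\mathcal L_{[D,Z]},\qquad \partial_{y_i}\mathcal L_Z=\mathcal L_{\partial_{y_i}Z}. \tag{2.3}$$

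## 2.2 The linear estimate

Let $\mathcal C=\{t<0,\ |X|\le2R|t|\}$. Its lateral boundary is spacelike, so no boundary condition is needed there. Put

$$v[s]=(v,s\,\partial_tv)(-s,s\,\cdot)\in\mathcal H^j:=H^j(B_{2R})\times H^{j-1}(B_{2R}),$$

with norm $\|\cdot\|_j$. Solving (2.2) defines bounded operators $S(s):v[1]\mapsto v[s]$ for $0<s\le1$. Dilation invariance gives $S(s)S(s')=S(ss')$.

**Lemma 2.1.** *There is $\beta_0>0$, independent of $j$, such that for $j\ge2$*
$$\|S(s)f\|_j\le C_j\,s^{\,j-3/2-\beta_0}\|f\|_j+C_{j,s}\|f\|_{j-1}.$$

*Proof.* On $\mathcal C$ we have $|A^\alpha\partial_\alpha v|\le\beta_0|t|^{-1}|\partial v|$ for some $\beta_0$. Let $\mathcal E_j(t)$ be the $L^2(B_{2R|t|})$ norm of the collection $(\partial\,\partial_X^Iv)_{|I|=j-1}$. Applying $\partial_X^I$ to (2.2) gives

$$\Box_m\partial_X^Iv=A^\alpha\partial_\alpha\partial_X^Iv+\mathcal R_I ,$$

where $\mathcal R_I$ contains at most $j-1$ derivatives of $v$, of which at most one is in time. For $-1\le t\le-s$ the usual energy estimate at order $j-1$ gives $\|\mathcal R_I\|_{L^2}\le C_{j,s}\|f\|_{j-1}$. The flux through the lateral boundary has a favourable sign. Hence

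$$\partial_t\mathcal E_j\le\beta_0|t|^{-1}\mathcal E_j+C_{j,s}\|f\|_{j-1},\qquad \mathcal E_j(-s)\le s^{-\beta_0}\mathcal E_j(-1)+C_{j,s}\|f\|_{j-1}.$$

The top-order part of $\|v[s]\|_j$ is comparable to $s^{j-3/2}\mathcal E_j(-s)$, and the rest is bounded by $C_{j,s}\|f\|_{j-1}$. ∎

We now fix an integer $k\ge\max(\beta_0+4,\ k_0+4,\ 10)$.

**Proposition 2.2.** *There are $\kappa\in(0,1]$ and a finite-rank projection $\Pi$ on $\mathcal H^{k-1}$, commuting with all $S(s)$, such that*

$$\|S(s)(1-\Pi)f\|_{k-1}\le Cs^\kappa\|f\|_{k-1}. \tag{2.4}$$

*Through $v\mapsto v[1]$, its range is identified with the space $E$ of smooth solutions of (2.2) on $\mathcal C$ that are annihilated by a polynomial in $D$ whose roots all satisfy $\operatorname{Re}\lambda\le0$.*

*Proof.* For $j\ge k-1$, Lemma 2.1 with $s=2^{-n}$ and Hennion's criterion show that $S(\frac12)$ has essential spectral radius less than $1$ on $\mathcal H^j$. So its spectrum outside the open unit disc consists of finitely many eigenvalues of finite multiplicity. Let $\Pi_j$ be the corresponding Riesz projection. On its kernel the spectral radius is less than $1$, which gives (2.4).

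We have $\operatorname{ran}\Pi_{j+1}\subset\operatorname{ran}\Pi_j$. We also have $\ker\Pi_{j+1}\subset\ker\Pi_j$, because the kernels are characterized by decay. Thus $\Pi_j=\Pi_{j+1}$ on $\mathcal H^{j+1}$, and by density the ranges coincide. Their elements are therefore smooth.

On this finite-dimensional space $S(s)$ extends to a group, so the solutions extend to all of $\mathcal C$. Since $s\partial_s(v[s])=(Dv)[s]$, the group is $s^D$. The eigenvalues $2^{-\lambda}$ of $S(\frac12)$ have modulus at least $1$ exactly when $\operatorname{Re}\lambda\le0$. Conversely, the data of an element of $E$ are a sum of generalized eigenvectors of $S(\frac12)$ with such eigenvalues. ∎

Let $\mathcal N\subset\mathcal H^{k-1}$ be the closed subspace of data satisfying the linearized constraints and $\Upsilon'=0$. It consists of the data of those solutions of (2.2) with $\Upsilon'\equiv0$, so it is invariant under $S(s)$. It is then invariant under the resolvent of $S(\frac12)$ on the unbounded component of the resolvent set, and hence under $\Pi$. We set

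$$E_0=E\cap\mathcal N=\Pi\mathcal N .$$

The elements of $E_0$ solve the linearization of (1). Since $[D,\partial_{y_i}]=-\partial_{y_i}$, the space $E_0$ is invariant under $D$ and $\partial_{y_i}$.

## 2.3 The nonlinear estimate

Let $\iota$ be a patch and write $\varepsilon_j=\varepsilon_j(\iota)$. Build data for (2.1) on $\{-1\}\times\bar B_R$ by setting $\gamma_{0\alpha}=0$ and determining $\partial_t\gamma_{0\alpha}$ from $\Upsilon=0$. For $\delta'>0$ let

$$\mathcal K_{\delta'}=\{-1\le t\le\mathfrak t(x)-\delta',\ \ |X|\le R-2(t+1)\}.$$

This is a compact subset of $\mathcal S$ with piecewise smooth spacelike future boundary. If $\varepsilon_k$ is small in terms of $\delta'$, the local theory gives a smooth solution $u$ of (2.1) on $\mathcal K_{\delta'}$. It solves (1), and by §1.2.3 we may regard it as part of $M$. For $j=k-1,k$, its $H^j\times H^{j-1}$ norms on time slices are at most $C_{\delta'}\varepsilon_j$, and at most $C\varepsilon_j$ when $t\le-\frac14$.

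Let $0<\delta\le\frac1{16}$ and $\delta'\le\delta/4$. **From here until $\delta$ is fixed in §3.3, constants written $C$ do not depend on $\delta$.** We allow the origin to be translated in $y$ by a vector of length at most $6$. Since $R\ge16$, the solution is still defined on $\mathcal C\cap\{-\frac14\le t\le-\frac\delta4\}$.

**Proposition 2.3.** *Let $\theta>0$ and $f=u[\frac14]$. If $\varepsilon_k$ is small in terms of $\delta$ and $\theta$, then for $\frac\delta4\le s\le\frac14$*

$$\|u[s]\|_k\le Cs\,\varepsilon_k+C_\delta\varepsilon_{k-1}, \tag{2.5}$$

$$\|u[s]-S(4s)f\|_{k-1}\le C_\delta\varepsilon_k^2, \tag{2.6}$$

*and there is $v\in E_0$ with*

$$\|v[1]\|_{k-1}\le C\varepsilon_{k-1},\qquad \|\Pi f-v[1]\|_{k-1}\le\theta\varepsilon_k . \tag{2.7}$$

*Proof.* For $|I|=k-1$, the Moser inequalities and (2.1) give

$$\big((m+\gamma)^{-1}\big)^{\alpha\beta}\partial_\alpha\partial_\beta\partial_X^Iu=A^\alpha\partial_\alpha\partial_X^Iu+O_{L^2}\big(C_\delta\varepsilon_{k-1}+C_\delta\varepsilon_k^2\big).$$

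Repeat the proof of Lemma 2.1 with the energy of the metric $m+\gamma$, using $\|\gamma\|_{C^1}\le C_\delta\varepsilon_k$. Since $k-\frac32-\beta_0\ge1$, we obtain (2.5) once $C_\delta\varepsilon_k\le\delta$.

Next, $u$ solves (2.2) with a source whose $H^{k-2}$ norm is at most $C_\delta\varepsilon_k^2$. This gives (2.6).

For (2.7), let $v[1]$ be the orthogonal projection of $\Pi f$ onto $E_0$. The first bound is clear. If the second failed, it would fail along a sequence with $\varepsilon_k\to0$. The quotients $f/\varepsilon_k$ are bounded in $\mathcal H^k$, so a subsequence converges in $\mathcal H^{k-1}$. Each $f$ satisfies the nonlinear constraints and $\Upsilon=0$, so the limit lies in $\mathcal N$. Its image under $\Pi$ then lies in $E_0$, a contradiction. ∎

# Chapter 3. Decay Estimates

From now on the bounce is strictly stable. We show that $E_0$ consists of pure gauge solutions, remove them by a change of coordinates, and prove Theorems 1.2 and 1.1. In §3.1 and in Proposition 3.3, linear spaces are complexified.

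## 3.1 From the linearized system to ODEs

**Proposition 3.1.** *Let $v$ be a solution of the linearization of (1) that is independent of $y$ and smooth on $\{t<0,\ |x|\le|t|\}$. Suppose $(D-\lambda)^nv=0$ for some $n$, with $\operatorname{Re}\lambda\le0$. Then $v$ is pure gauge on $\{|x|<-t\}$.*

*Proof.* We use the coordinates (1.5), in which $D=-\partial_\tau+y\cdot\partial_y$, and we replace $\rho$ by $\phi\in(p,q)$ when convenient. Since $|t|=e^{-\tau}/(aW)$, a function of $(t,x)$ that is homogeneous of degree $\lambda$ and smooth up to $|x|=|t|$ has the form $e^{-\lambda\tau}f(\phi)$ with $a^\lambda f\in C^\infty([p,q])$. In particular

$$f=O(1),\qquad f'=O(d^{-1}). \tag{3.1}$$

We also note that

$$\operatorname{Re}\lambda\le0\ \text{ and }\ \lambda(2-\lambda)\in[0,\infty)\quad\Longrightarrow\quad\lambda=0. \tag{3.2}$$

*Step 1: the level sets of $\phi$.* Consider any solution of (1) with $N^2:=g^{-1}(d\phi,d\phi)>0$. Let $\mathsf n=\nabla\phi/N$. Let $\mathrm{II}$, $\vartheta$ and $\mathring{\mathrm{II}}$ be the second fundamental form of the level sets $\Sigma$, its trace and its trace-free part. Write $\hat z=\frac12N^2$ and ${}'=N^{-1}\mathsf n$. The scalar field equation, the variation formula for the mean curvature and the Codazzi equation give

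$$\hat z'+\vartheta N=V',\qquad \mathsf n\vartheta=-\tfrac13\vartheta^2-|\mathring{\mathrm{II}}|^2-(N^2+V)-N\,\Box_\Sigma N^{-1},\qquad \operatorname{div}_\Sigma\mathring{\mathrm{II}}=\tfrac23d\vartheta . \tag{3.3}$$

Eliminating $\vartheta$ between the first two yields

$$\hat z''=\mathcal G(\phi,\hat z,\hat z')+|\mathring{\mathrm{II}}|^2+N\,\Box_\Sigma N^{-1}. \tag{3.4}$$

These are differential consequences of (1), so their linearizations hold for $v$.

The scalar $\hat z-z(\phi)$ and the tensor $\mathring{\mathrm{II}}$ vanish on the bubble. Their linearizations are therefore unchanged when a pure gauge term is added to $v$. Let $Y$ be the linearization of $\hat z-z(\phi)$. It is smooth up to $|x|=|t|$, because $z\in C^\infty([p,q])$, and $(D-\lambda)^nY=0$.

In the open wall region, subtract from $v$ a term $\mathcal L_Z$ with $Z$ independent of $y$, so that $\psi$ and the mixed components $\delta g_{\rho\tau}$, $\delta g_{\rho y_i}$ vanish. To do so, take $Z^\rho=\psi/\dot\Phi$ and find the other components by integrating in $\rho$. In this gauge $Y=\delta\hat z$, and (3.4) linearizes to

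$$JY=\frac{1}{2za^2}\,(\partial_\tau^2+2\partial_\tau)Y. \tag{3.5}$$

*Step 2: $Y=0$.* Otherwise some $(D-\lambda)^jY$ equals $e^{-\lambda\tau}f(\phi)$ with $f\ne0$. By (3.5), $-Jf=\lambda(2-\lambda)f/(2za^2)$. Since $JY_-=0$, integration by parts on a compact subinterval of $(p,q)$ gives

$$\int PY_-^2\,\big|(f/Y_-)'\big|^2=\lambda(2-\lambda)\int\frac{P|f|^2}{2za^2}+\Big[P\big(\bar ff'-|f|^2Y_-'/Y_-\big)\Big].$$

By (3.1), (1.3) and $P\simeq d^2$, the boundary terms are $O(d)$ and the integrand on the right is bounded. We may therefore let the subinterval tend to $(p,q)$. Then (3.2) gives $\lambda=0$, and $f$ is a multiple of $Y_-$. But $f$ is bounded and $Y_-$ is not. So $f=0$, a contradiction.

Consequently $\delta g_{\rho\rho}=0$, and $\delta g=a^2\varkappa$ for a $\rho$-dependent symmetric tensor $\varkappa$ in the variables $(\tau,y)$, independent of $y$. The linearized shape operator is $\frac12\omega^{-1}\partial_\rho\varkappa$.

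*Step 3: $\partial_\rho\varkappa=0$.* Let $\mathsf T=\partial_\rho\varkappa$. The first equation in (3.3) gives $\delta\vartheta=0$, so $\mathsf T$ is trace-free for $\omega$. The third shows that it is divergence-free. In the frame $e_0=\partial_\tau$, $e_i=e^{-\tau}\partial_{y_i}$ these two facts give

$$(\partial_\tau+3)\mathsf T_{00}=0,\qquad (\partial_\tau+3)\mathsf T_{0i}=0 .$$

This frame commutes with $D$, and $\frac12\omega^{-1}\mathsf T$ is the gauge-invariant linearization of $\mathring{\mathrm{II}}$. So all components of $\mathsf T$ are annihilated by $(\partial_\tau+\lambda)^n$. Since $\lambda\ne3$, we get $\mathsf T_{00}=\mathsf T_{0i}=0$, and then $\mathsf T_{11}+\mathsf T_{22}=0$.

It remains to treat the trace-free part of $\varkappa(e_i,e_j)$. This equals the trace-free part of $\gamma_{y_iy_j}$ in the original $v$, because gauge terms independent of $y$ do not change it. Let $\chi$ be one of its components. By the $O(2)$ symmetry in $y$, the trace-free $yy$ part of the linearized equations involves no other component. It reads $\Box_{\bar g}\chi=0$, that is,

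$$(Q\chi')'=\frac a{\sqrt{2z}}\,(\partial_\tau^2+2\partial_\tau)\chi,\qquad Q=a^3\sqrt{2z}\simeq d^2 . \tag{3.6}$$

For a solution $e^{-\lambda\tau}f$ satisfying (3.1) we get

$$\int_p^qQ|f'|^2=\lambda(2-\lambda)\int_p^q\frac{a}{\sqrt{2z}}\,|f|^2 .$$

So either $f=0$, or $\lambda=0$ and $f$ is constant.

Suppose a solution of (3.6), smooth up to $|x|=|t|$, satisfied $D\chi=1$. It would equal $\log|t|$ plus a smooth function of $\xi$, so $\partial_\tau\chi=-1$ and $\chi'=O(d^{-1})$. Integrating (3.6) over $(p,q)$ would give $0=-2\int a/\sqrt{2z}$, which is false. Applying these two facts to the last two nonzero terms of the chain $(D-\lambda)^j\chi$ shows that $\chi$ is constant. Hence $\mathsf T=0$.

*Step 4.* The perturbation is now tangent to the family $d\rho^2+a^2(\omega+\epsilon\varkappa)$, with $\phi=\Phi$. For such warped products, (1) reduces to $\operatorname{Ric}(\omega+\epsilon\varkappa)=2(\omega+\epsilon\varkappa)$. In dimension three this says that $\varkappa$ preserves constant curvature $1$ to first order. On a simply connected domain it follows that $\varkappa=\mathcal L_{Z'}\omega$ for some vector field $Z'$ (see [Ca]; the condition on $\varkappa$ is the integrability condition of the prolonged Killing equation, in any signature). So the perturbation is $\mathcal L_{Z'}$. ∎

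## 3.2 The non-decaying modes are pure gauge

Let $\mathcal U$ be the interior of $\mathcal C\cap\{|x|<|t|\}$. It is convex.

**Lemma 3.2.** *If $Z$ is a smooth vector field on $\mathcal U$ and $\mathcal L_Z$ extends smoothly to $\bar{\mathcal U}\cap\{t<0\}$, then so does $Z$.*

*Proof.* The tensor $\bar\nabla^2Z$ is a linear combination of $\operatorname{Riem}(\bar g)\,Z$ and first derivatives of $\mathcal L_Z\bar g$. So $(Z,\bar\nabla Z)$ solves a linear ODE along segments from a fixed point of $\mathcal U$, and is locally bounded up to the boundary. Differentiating the identity bounds all higher derivatives. ∎

**Proposition 3.3.** *Every $v\in E_0$ is pure gauge on $\mathcal U$.*

*Proof.* Suppose not. Among the generalized eigenspaces of $D$ in $E_0$ that contain an element $v$ which is not pure gauge, choose one whose eigenvalue $\lambda$ has least real part. Each $\partial_{y_i}v$ lies in the generalized eigenspace for $\lambda-1$, so $\partial_{y_i}v=\mathcal L_{Z_i}$ on $\mathcal U$.

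The fields with $\mathcal L_Z=0$ are conformal Killing fields of $m$. They are polynomials of degree at most $2$, so on them $[D,\cdot]$ has eigenvalues in $\{-1,0,1\}$.

The space of all $Z$ with $\mathcal L_Z\in E_0|_{\mathcal U}$ is thus finite-dimensional, and by (2.3) it is invariant under $[D,\cdot]$. We may therefore take each $Z_i$ in the generalized eigenspace for $\lambda-1$. Then $\partial_{y_1}Z_2-\partial_{y_2}Z_1$ is a Killing field in the generalized eigenspace for $\lambda-2$. Since $\operatorname{Re}\lambda-2<-1$, it vanishes. Hence

$$Z=\int_0^1\sum_iy_i\,Z_i(t,x,\theta y)\,d\theta$$

satisfies $\partial_{y_i}Z=Z_i$ and is a generalized eigenvector of $[D,\cdot]$ for $\lambda$.

The difference $v-\mathcal L_Z$ is independent of $y$ and is annihilated by a power of $D-\lambda$. By Lemma 3.2 it is smooth up to $|x|=|t|$. By Proposition 3.1 it is pure gauge, and then so is $v$. This is a contradiction. ∎

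The next statement carries this across the horizons.

**Corollary 3.4.** *There is a linear map $v\mapsto Z_v$ from $E_0$ to smooth vector fields on $\mathcal C\cap\{t\ge-1\}$ such that $\mathcal L_{Z_v}$ solves (2.2) and*
$$\|(v-\mathcal L_{Z_v})[s]\|_{k-1}\le Cs\,\|v[1]\|_{k-1},\qquad 0<s\le1 .$$

*Proof.* It suffices to treat a basis. By Proposition 3.3 and Lemma 3.2, $v=\mathcal L_Z$ on the light cone $\{|X|\le|t|\}$, with $Z$ smooth. Since $\Upsilon'(v)=0$, (2.3) gives $\Box_{\bar g}Z+\operatorname{Ric}(\bar g)Z=0$ there. Extend the Cauchy data of $Z$ at $t=-1$ smoothly from $\bar B_1$ to $\bar B_{2R}$, and let $Z_v$ be the corresponding solution of this wave equation.

Then $v-\mathcal L_{Z_v}$ solves (2.2), with smooth data that vanish on $B_1$. Its value $[s]$ depends only on the data in $B_{1+2Rs}$. For small $s$, cutting off the data outside $B_{1+4Rs}$ makes their $\mathcal H^{k-1}$ norm $O(s^n)$ for every $n$. By the semigroup property, $\|S(s)\|$ grows at most like a fixed power of $1/s$. ∎

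## 3.3 Contraction and end of the proof

*Proof of Theorem 1.2.* We work in the coordinates of §2.3, with $\varepsilon_k$ small enough that causal curves satisfy $|dX/dt|\le1+\delta$. The geodesic $c$ starts at $t=-1$ with $|X|\le4$. It reaches $t=-\delta$ at a point $(x_1,y_1)$ with $|(x_1,y_1)|\le6$.

**Case 1: $|x_1|\ge2\delta$.** The possible points $(-\delta,x_1,y_1)$ form a compact subset $\mathcal X$ of the two Friedmann wedges. On its causal future in the bubble we have $t<c_*|x|$ and $|X|\le7+t$. Hence $t\le t_*$ and $|X|\le7+t_*$ there. Because the conformal time is finite, this future projects to a bounded subset of $\mathbb H^3$ in each wedge.

Fix $T_1$ large. By (1.4), on every geodesic ball of radius $4r$ in $\{T=T_1\}$, the data of the bubble in normal coordinates satisfy the hypothesis of Theorem 1.6 with $\epsilon/2$. The balls centred near $J^+(\mathcal X)$ have small coordinate size when $T_1$ is large, so they lie in $\{t\le t_*+1,\ |X|\le t_*+8\}$. By the choice of $R$, they lie in the interior of $\mathcal K_{\delta'}$ for a small enough $\delta'$.

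If $\varepsilon_k$ is small, then $u$ is small in $C^{k_0+1}(\mathcal K_{\delta'})$. So $c$ reaches $\{T=T_1\}$ near $J^+(\mathcal X)$, and the ball centred at the point of arrival satisfies the hypothesis of Theorem 1.6. This ball is acausal, because $T$ remains a time function on $\mathcal K_{\delta'}\cap\{T\ge T_1\}$. This is alternative (i).

**Case 2: $|x_1|<2\delta$.** Translate so that $y_1=0$, and take $f$ and $v$ from Proposition 2.3. We have

$$S(4s)f=S(4s)(1-\Pi)f+S(4s)(\Pi f-v[1])+v[4s].$$

Let $Z$ be the pull-back of $Z_v$ by the dilation with factor $4$. By (2.4), (2.6), (2.7) and Corollary 3.4, for $\frac\delta4\le s\le4\delta$,

$$\|(u-\mathcal L_Z)[s]\|_{k-1}\le C\delta^\kappa\varepsilon_{k-1}+o_\delta(\varepsilon_k).$$

Here $o_\delta(\varepsilon_k)/\varepsilon_k\to0$ as $\varepsilon_k\to0$ with $\delta$ fixed, uniformly in the patch.

*The change of coordinates.* Rescale the coordinates by the factor $\delta$, keeping the names $u$ and $Z$, and let $\Omega=\mathcal C\cap\{-4\le t\le-\frac14\}$. The function $u$ solves (2.1), and $u-\mathcal L_Z$ solves (2.2) with a source of size $C_\delta\varepsilon_k^2$ in $H^{k-2}(\Omega)$. These equations are dilation invariant and express time derivatives through space derivatives. Together with (2.5) they give

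$$\|u\|_{H^k(\Omega)}\le C\delta\varepsilon_k+C_\delta\varepsilon_{k-1},\qquad \|u-\mathcal L_Z\|_{H^{k-1}(\Omega)}\le C\delta^\kappa\varepsilon_{k-1}+o_\delta(\varepsilon_k).$$

Since $E_0$ has finite dimension, we also have $\|Z\|_{C^{k+1}(\Omega)}\le C_\delta\varepsilon_{k-1}$.

The map $\Theta=\mathrm{id}-Z$ embeds $\Omega'=\{-2\le t\le-1,\ |X|\le R|t|\}$ into $\Omega$. Let $u'$ be the perturbation corresponding to $\Theta^*(g,\phi)$. By Taylor's formula,

$$\|u'\|_{H^k(\Omega')}\le C\big(\|u\|_{H^k(\Omega)}+\|Z\|_{C^{k+1}}\big),$$

$$\|u'-(u-\mathcal L_Z)\|_{H^{k-1}(\Omega')}\le C\|Z\|_{C^{k+1}}\big(\|u\|_{H^k(\Omega)}+\|Z\|_{C^{k+1}}\big)\le C_\delta\varepsilon_k^2 .$$

By Fubini's theorem and Chebyshev's inequality there is $s'\in[1,2]$ such that, for both $j=k-1$ and $j=k$, the $H^j\times H^{j-1}$ norm of $(u',\partial_tu')$ on $\{t=-s'\}$ is at most $C\|u'\|_{H^j(\Omega')}$. Define

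$$\iota'(X)=\Theta(-s',s'X),\qquad X\in\bar B_R .$$

This embedding is $C^1$-close to a flat ball in a time slice. So it is spacelike and acausal in the chart, and by causal convexity it is a patch. Dilations are isometries of the bubble, and therefore

$$\varepsilon_k(\iota')\le C\delta\,\varepsilon_k+C_\delta\,\varepsilon_{k-1},\qquad \varepsilon_{k-1}(\iota')\le C\delta^\kappa\varepsilon_{k-1}+o_\delta(\varepsilon_k). \tag{3.7}$$

In the rescaled coordinates, $c$ satisfies $|X|\le2+(1+\delta)|t+1|$. It therefore crosses $\iota'$.

*The geodesic.* Return to the coordinates before rescaling. Between the two crossings $|t|\ge\delta/2$, so $|x|\le6|t|$, $w\simeq|t|$ and $|\partial_tw|\le C$. Let $\mathsf e=-g(\dot c,\partial_t)\simeq w^{-2}\dot t$. The geodesic equation gives

$$\dot{\mathsf e}=-\tfrac12(\partial_tg)(\dot c,\dot c)=-\mu^2\frac{\partial_tw}{w}-\tfrac12w^{-2}(\partial_t\gamma)(\dot c,\dot c).$$

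Hence $|d\mathsf e^2/dt|\le C\mu^2|t|^{-3}+C_\delta\varepsilon_k\mathsf e^2$, and for small $\varepsilon_k$

$$\mathsf e\le C\big(e(\iota)+\mu/|t|\big). \tag{3.8}$$

At the second crossing the unit normal is close to $w\,\partial_t$, and $w\simeq\delta$. So

$$e(\iota')\le C\delta\,e(\iota)+C\mu . \tag{3.9}$$

For $-1\le t\le-\frac12$, (3.8) gives $\dot t\le Ce(\iota)$, which is the lower bound on the affine length. The proper time is at most $C\int dt/|t|\le C\log(2/\delta)$. At the first crossing $|x|\le1+2\delta$.

*Choice of the constants.* Fix $\delta$ so that the coefficients $C\delta$ and $C\delta^\kappa$ in (3.7) and (3.9) are at most $\frac14$, and so that $\bar\phi([-1-2\delta,1+2\delta])$ lies in the interior of a compact interval $I\subset(\phi_-,\phi_+)$. Put $\nu=1/(4C_\delta)$, with $C_\delta$ from (3.7). Finally take $\varepsilon_{**}$ so small that all the smallness conditions above hold and that $o_\delta(\varepsilon_k)\le\frac\nu4\varepsilon_k$ in (3.7). Then

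$$\mathbf E(\iota')\le\big(\tfrac14\varepsilon_{k-1}+\tfrac\nu4\varepsilon_k\big)+\big(\tfrac\nu4\varepsilon_k+\tfrac14\varepsilon_{k-1}\big)=\tfrac12\mathbf E(\iota).$$

This is alternative (ii). ∎

## 3.4 Proof of the main theorem

*Proof of Theorem 1.1.* Consider the Cauchy surface $\{\xi_0=1\}$ of $\bar M$. Each of its points is sent by a rotation and a boost, taken from a compact set, to a point $(t,x,y)=(-1,x_0,0)$ with $|x_0|\le\sqrt2$. Pulling back $\{-1\}\times\bar B_R$ by these isometries gives a compact family of patches in the bubble. They all lie in a compact slab $\{|\xi_0|\le C\}$, and their inner balls cover $\{\xi_0=1\}$.

By Cauchy stability, for small $\varepsilon$ this slab embeds in $M$, with its slices as Cauchy surfaces. The patches remain spacelike and acausal, and they satisfy $\varepsilon_k\le C\varepsilon$. So every inextendible causal geodesic $c$ crosses a patch $\iota_0$ with $\mathbf E(\iota_0)\le C\varepsilon\le\varepsilon_{**}$.

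Apply Theorem 1.2 repeatedly. If alternative (i) occurs at some step, then $c$ is of type $\pm$ and is future complete by Theorem 1.6.

Otherwise we obtain patches $\iota_n$ with $\mathbf E(\iota_n)\le C2^{-n}\varepsilon$ and $e(\iota_n)\le e(\iota_0)+2C$. The affine length between consecutive crossings is then bounded below, so $c$ is future complete and of type $0$. The types exclude each other, because they prescribe different behaviour of $\phi$ along $c$.

A geodesic meets the core of a de Sitter ball transversally. So the two subsets of $S^3$ of type $\pm$ are open. In the bubble, the normal geodesics from the two poles are comoving geodesics of the two Friedmann regions. By (1.4) and Cauchy stability, for small $\varepsilon$ the corresponding geodesics of $M$ are of types $-$ and $+$. Since $S^3$ is connected, the complement of the two open sets is nonempty, and it separates them. ∎

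# Appendix A

We construct strictly stable bounces. The existence part is the classical overshoot–undershoot argument (compare [JS]). A sliding argument gives the sign of $Y_-$, and Sard's theorem gives nondegeneracy.

**Proposition A.1.** *If* (V) *and (4) hold, there is a bounce with $Y_->0$ on $[p,q)$. For almost every $\Lambda\in\mathcal I$, every such bounce for $V=U+\Lambda$ is strictly stable.*

*Proof. Step 1: three outcomes.* For $p\in(\phi_-,0)$, let $(0,\rho_p)$ be the largest interval on which the solution of Lemma 1.3 exists with $a>0$, $N>0$ and $\Phi<\phi_+$. Since $\ddot a\le-\frac13(\min V)\,a$, we have $\rho_p<\infty$. As $\rho\to\rho_p$, the function $a$ has a limit by concavity, $\Phi$ has a limit $q$ by monotonicity, and $a^3N$ has a limit by (1.1).

If $\lim a>0$, the solution continues past $\rho_p$, and there are two possibilities.

- *Overshoot:* $q=\phi_+$ and $N(\rho_p)>0$.
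- *Undershoot:* $N(\rho_p)=0$. Then $V'(q)=\dot N(\rho_p)\le0$, and equality is excluded by uniqueness. So $q\in(0,\phi_+)$.

Both conditions are open in $p$, by transversality.

Suppose instead that $a\to0$. If $\lim a^3N>0$, then (1.1) gives $|\ell|\le N$ near $\rho_p$, so $\log a$ stays bounded, which is false. Hence $a^3N\to0$, and

$$N\le a^{-3}\int_\rho^{\rho_p}a^3|V'|=O(\rho_p-\rho),\qquad \dot a\to-1 .$$

Read backwards, the solution is then the one of Lemma 1.3 starting from $q$. As $\Phi<q$, we have $V'(q)<0$. So $q\in(0,\phi_+)$ and the solution is a bounce.

In all three cases $q>0$.

*Step 2: undershoot for $p$ near $0$.* Let $H^2=V(0)/3$ and $a_0=H^{-1}\sin H\rho$. As $p\to0$, $\dot\Phi/|p|$ converges locally uniformly on $[0,\pi/H)$ to a function $f$ that is positive for small $\rho>0$. Differentiating the linearized equation gives

$$\frac d{d\rho}\Big(a_0^5\,\frac d{d\rho}\frac f{a_0}\Big)=\big(V''(0)+4H^2\big)\,a_0^4\,f .$$

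Suppose $f\ge0$ throughout. Then (4) makes $a_0^5\,\frac d{d\rho}(f/a_0)$ less than a negative constant near $\pi/H$, so $f/a_0\to-\infty$, which is absurd. Thus $f$ takes a negative value, and all $p$ near $0$ undershoot.

*Step 3: overshoot for $p$ near $\phi_-$.* Fix $\hat\phi\in(\phi_-,0)$ and $L>0$. As $p\to\phi_-$, the solution converges locally to the round sphere with $\Phi\equiv\phi_-$, on which $\ell\to-\infty$. Moreover $\ell$ is decreasing. So for $p$ near $\phi_-$ we have $\ell\le-L$ whenever $\Phi\ge\frac12(\phi_-+\hat\phi)$.

From that value up to $\hat\phi$ we have $dN/d\phi=V'/N-3\ell\ge3L$, and afterwards $z_p-V$ increases. Therefore $p$ overshoots, and

$$\min_{[\hat\phi,\phi_+]}z_p\to\infty\qquad(p\to\phi_-). \tag{A.1}$$

*Step 4: sliding.* Let $p_*$ be the supremum of those $p$ for which all of $(\phi_-,p)$ overshoots. By Steps 2 and 3, $p_*\in(\phi_-,0)$. By openness it neither overshoots nor undershoots. It therefore gives a bounce, with end values $p_*,q_*$.

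We claim that $z_p>z_{p_*}$ on $[p_*,q_*]$ for all $p\in(\phi_-,p_*)$. By (A.1) this holds for $p$ near $\phi_-$. At the first $p$ for which it failed, the two graphs would touch. The contact point would be interior, since $z_p>0=z_{p_*}$ at the ends. The graphs would then be tangent, and they would coincide by uniqueness for (1.2). This is impossible.

Hence $Y_-=-\partial_pz_p|_{p=p_*}\ge0$. As $Y_-$ is a nontrivial solution of $JY=0$, it is positive on $[p_*,q_*)$.

*Step 5: nondegeneracy.* By Step 1 and its mirror image, the map

$$G(p,q,\Lambda)=\big(z_p-z_q,\ z_p'-z_q'\big)\big|_{\phi=0}$$

is defined and smooth on $(\phi_-,0)\times(0,\phi_+)\times\mathcal I$. Bounces are zeros of $G$. Consider one for which $Y_->0$ but $Y_+$ is a multiple of $Y_-$. Then $Y_-$ is smooth on $[p,q]$.

Since $\partial_\Lambda\mathcal G=1$, both $F=\partial_\Lambda z_p$ and $F=\partial_\Lambda z_q$ solve $JF=1$. They therefore satisfy

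$$\big(P\,(Y_-F'-Y_-'F)\big)'=PY_- .$$

The first is smooth at $p$ and the second at $q$, and $P$ vanishes at both points. Integrating over $(p,0)$ and $(0,q)$ respectively, we find for $F=\partial_\Lambda(z_p-z_q)$ that

$$P\,(Y_-F'-Y_-'F)\big|_{\phi=0}=\int_p^qPY_->0 .$$

So $\partial_pG$ and $\partial_\Lambda G$ are linearly independent. The bounce thus lies on the one-dimensional manifold of regular zeros of $G$. Since $\partial_pG$ and $\partial_qG$ are parallel, it is a critical point of the function $\Lambda$ on this manifold. By Sard's theorem, the corresponding values of $\Lambda$ form a null set. ∎
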